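\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\Bbbk}
\newcommand{\hemb}{\overline{Emb}}
\newcommand{\fr}{\mathsf F}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cre}{cr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Cabling and the Hodge decomposition for knots in arbitrary manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be any compact $d$-manifold with boundary, $d\geq4$. We prove that the cabling maps act as Adams operations on the homotopy and homology of the space of long knots in $M$ modulo immersions. Their eigenspaces form a Hodge decomposition, which exists in each degree once finitely many explicit primes are inverted. In Euclidean space it is Turchin's decomposition, as he predicted. We then show that for every $k\leq d-3$ the higher homotopy groups of the space of $k$-dimensional knots in $M$ are assembled from the multilinear Hodge summands of one-dimensional string links. Hence, up to regrading and away from small primes, they depend only on the parity of $k$. For Euclidean space and rational coefficients this was known from the formality of the little discs operads. Our proof uses no formality and needs no hypothesis on the topology of $M$. Finally, at a prime $p$ the space of long knots in Euclidean space splits as a product of $p-1$ spaces.
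\end{abstract}

\maketitle
\tableofcontents

\section*{Plan of the paper. Main results}

There are three parts. Part 1 introduces the spaces, reviews earlier work, and recalls the multiple disjunction theorem, which is the only deep input to the main result.

Part 2 treats one-dimensional knots. Theorem~\ref{t:one} constructs the Hodge decomposition in an arbitrary manifold from the cabling maps. Theorem~\ref{t:eucl} shows that in Euclidean space it is the decomposition of \cite{T}, which confirms the prediction of \cite[Section~6]{T}.

Part 3 contains the main result, Theorem~\ref{t:main}. For $1\leq k\leq d-3$, $q\geq2$ and $N=\lfloor\frac{q+d-3}{d-k-2}\rfloor$ it gives an isomorphism
$$
\pi_q\hemb(D^k,M)\otimes\Z[\tfrac1{N!}]\;\cong\;\bigoplus_{i=1}^N\bigl(C_{i,\,q+i(k-1)}\otimes\sgn^{k-1}\bigr)^{S_i}.
$$
Here $C_{i,t}$ is a direct summand of the $t$-th homotopy group of the space of $i$-component string links in $M$, with the same primes inverted. It does not depend on $k$. The same formula holds in homology for $d\geq2k+2$, with a different $N$. Thus the periodicity in $k$ predicted by \cite[Conjecture~12.1]{T} holds in every ambient manifold, includes torsion, and is a consequence of cabling. Theorem~\ref{t:split} describes what remains of the decomposition at small primes.

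We do not settle the best known question raised in \cite{T}, whether rational Vassiliev invariants detect the orientation of a knot (see \cite{Ku} for recent progress). Nor do we compute the groups $C_{i,t}$ for general $M$.

\part{Introduction}

\section{Knots modulo immersions}\label{s:intro}

Throughout, $M$ is a compact smooth manifold of dimension $d\geq4$ with nonempty boundary. Fix a box $B=[0,1]^d\subset M$ meeting $\partial M$ in its bottom face. For $1\leq k\leq d-3$ choose an unknotted $k$-disc in $B$ with boundary in that face. Denote by $\hemb(D^k,M)$ the homotopy fiber of
$$Emb_\partial(D^k,M)\to Imm_\partial(D^k,M)$$
over this disc, which also serves as base point. For $M=D^d$ this is the space $\hemb(\mathbb R^k,\mathbb R^d)$ of \cite{T}.

Turchin split the rational homotopy and homology of $\hemb(D^1,D^d)$ by applying the Hodge idempotents of Gerstenhaber--Schack and Loday to Sinha's spectral sequence. He made two predictions. First, the $i$-th summand should be the $n^i$-eigenspace of $n$-fold cabling, by analogy with power maps of loop spaces \cite{BFG}. Second, the same graph-complexes, with suitable signs and shifts, should compute the rational homotopy of $\hemb(D^k,D^d)$ for $d\geq2k+2$.

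The second prediction was proved by Arone and Turchin \cite{AT1,AT2} and extended to $d\geq k+3$ by Fresse, Turchin and Willwacher \cite{FTW}. Willwacher \cite{Wi} has constructed real graph models for other targets. All of this rests on formality theorems. In the Euclidean models the Hodge splitting is governed by self-maps of the source sphere (see also \cite{TW}). So for rational coefficients, $M=D^d$ and large $d$, the first prediction is close to what is implicit in those papers.

Several ingredients below have known counterparts. For classical knots, cabling has eigenvalues $n^i$ on Jacobi diagrams \cite{KSA}, and Jacobi diagrams in handlebodies form polynomial functors on free groups \cite{HM,Ka}. Boavida de Brito and Horel \cite{BH} kill differentials for long knots in Euclidean space using an operator with distinct eigenvalues, which in their case comes from a Galois action. The operators used here are geometric, and this is why they exist for every $M$ and act on torsion.

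\section{Thickened knots}\label{s:bodies}

Fix a closed $(d-1)$-cube $D$ in the interior of the bottom face of $B$. A \emph{body} is a compact codimension zero submanifold $A\subset B$ that meets $\partial B$ exactly in $D$ and agrees near the bottom with the cylinder over $D$. Corners are allowed and are rounded without comment. A \emph{collar} is a body isotopic to a thin cylinder over $D$.

Let $F(A)$ be the homotopy fiber of $Emb(A,M)\to Imm(A,M)$ over the inclusion $\iota$, all maps being required to equal $\iota$ near $D$. If $A$ is a collar with one unknotted $k$-handle, then $F(A)\simeq\hemb(D^k,M)$. Indeed, normal framings of the core contribute equally to embeddings and to immersions.

\begin{definition}
A \emph{morphism} $A\to A'$ is a diffeomorphism $G$ of $B$ with $G(A)\subset A'$ that is the identity near $\partial B$ and is isotopic to the identity through such diffeomorphisms. We extend $G$ to $M$ by the identity and define
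$$F(G)\colon F(A')\to F(A),\qquad f\mapsto G^{-1}\circ f\circ G|_A,$$
with the same formula on paths of immersions.
\end{definition}

This makes $F$ a contravariant functor from bodies to pointed spaces. Inclusions are the morphisms with $G=\mathrm{id}$.

We write $h_q$ for either $\pi_q$ with $q\geq2$, or $H_q(-;\Z)$. Whenever homology is used for $k$-dimensional knots, we assume $d\geq2k+2$.

\section{Multiple disjunction}

A cube of spaces or of chain complexes is \emph{$c$-cartesian} if the map from its initial vertex to the homotopy limit of the other vertices is $c$-connected. Its total fiber then has no homotopy, respectively homology, below degree $c$.

Let $A$ be a body. Let $Q_1,\dots,Q_r$, $r\geq2$, be pairwise disjoint unions of handles attached to $A$, all of index at most $l\leq d-3$. For $S\subset\{1,\dots,r\}$ put $A_S=A\cup\bigcup_{a\in S}Q_a$.

\begin{thm}[Goodwillie--Klein \cite{GK}; see also \cite{GW}]\label{t:gk}
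The cube $S\mapsto Emb(A_S,M)$ is $\bigl(3-d+r(d-l-2)\bigr)$-cartesian.
\end{thm}

\begin{cor}\label{c:gk}
(a) The cube $S\mapsto F(A_S)$ is $\bigl(3-d+r(d-l-2)\bigr)$-cartesian.

(b) Suppose that $A$ is also built from a collar by handles of index at most $l$, where $l\geq1$ and $e=d-2l-1\geq1$. Then the cube of singular chain complexes $S\mapsto C_*F(A_S)$ is $\lceil re/2\rceil$-cartesian.
\end{cor}

\begin{proof}
By Smale--Hirsch theory the cube of immersion spaces is cartesian. This gives (a).

For (b), each edge of the cube in (a) is $e$-connected by general position. By (a), a face of dimension $t\geq2$ is $\kappa_t$-cartesian, where
$$\kappa_t=e+(t-2)(d-l-2)\geq e(t-1).$$
Put $\kappa_1=e$. The sequence $\kappa_t$ is nondecreasing and $\kappa_t\geq et/2$.

The dual Blakers--Massey theorem \cite[Theorem~2.6]{G} says that such a cube is $\kappa$-cocartesian, where $\kappa$ is the minimum of $r-1+\sum_\alpha\kappa_{t_\alpha}$ over all partitions $r=\sum t_\alpha$. Thus $\kappa\geq r-1+re/2$. A $\kappa$-cocartesian $r$-cube of chain complexes is $(\kappa-r+1)$-cartesian.
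\end{proof}

\part{One-dimensional knots}

\section{String links as a functor on free groups}

An \emph{arc body} is a collar with finitely many $1$-handles attached. Its fundamental group, based in $D$, is free. If there are $m$ handles, $F(A)$ is the space of $m$-component string links in $M$ modulo immersions.

\begin{prop}\label{p:functor}
Let $A,A'$ be arc bodies. Every homomorphism $\pi_1A\to\pi_1A'$ is induced by a morphism $G$, and the map $h_qF(A')\to h_qF(A)$ induced by $G$ depends only on this homomorphism.
\end{prop}

\begin{proof}
Call an embedding $A\to B$ \emph{untwisted} if its derivative $A\to GL_d$ is null-homotopic relative to $D$. Since $d\geq4$, homotopic systems of disjoint arcs are isotopic. Each arc has two normal framings up to homotopy. They are distinguished by the derivative, because $\pi_1SO(d-1)\cong\pi_1SO(d)$. Hence isotopy classes of untwisted embeddings $A\to A'$ correspond bijectively to homomorphisms $\pi_1A\to\pi_1A'$.

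For the same reason every untwisted embedding is isotopic in $B$ to the inclusion. By isotopy extension it is the restriction of a morphism. Conversely, restrictions of morphisms are untwisted. This proves the first claim.

Suppose that $G_0$ and $G_1$ induce the same homomorphism. Their restrictions to $A$ are isotopic inside $A'$. Extending this isotopy, we deform $G_0$ through morphisms until it agrees with $G_1$ on $A$. Then $F(G_1)$ equals $F(G_0)$ followed by postcomposition with $H=G_1^{-1}G_0$, and $H$ fixes $A$ pointwise.

Choose an isotopy $H_t$ from the identity to $H$. The loop $H_t\iota$ is contractible in $Imm(A,B)$, because this space is a product of copies of $\Omega SO(d)$ and $\pi_2SO(d)=0$. The isotopy and the contraction give a homotopy from the identity of $F(A)$ to postcomposition with $H$. This settles the case of homology.

During the homotopy the base point describes a loop in the subspace $F_B(A)$ of links and regular homotopies contained in $B$. We must show that such loops act trivially on $\pi_qF(A)$. The space $F_B(A)$ is equivalent to the space of string links, modulo immersions, in a small box placed against the boundary and containing one foot of each arc. Inserting such a string link at the feet defines a map
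$$F_B(A)\times F(A)\to F(A).$$
Its restrictions to the two factors are homotopic to the inclusion and to the identity. So the action is trivial.
\end{proof}

Thus $h_qF(A)=P_q(\pi_1A)$ for a contravariant functor $P_q$ from finitely generated free groups to abelian groups. If $M=D^d$, then $F(A)$ is an H-space under stacking, and we may also allow $h_1=\pi_1$.

\begin{definition}
Let $A$ have one handle, with generator $x\in\pi_1A$. For $n\in\Z$, the \emph{cabling map} $\Phi_n$ of $\hemb(D^1,M)\simeq F(A)$ is $F(G)$, where $G$ induces $x\mapsto x^n$.
\end{definition}

In other words, $\Phi_n$ replaces a knot by its satellite with an untwisted pattern of winding number $n$. For $M=D^d$ this is the map of \cite[Section~6]{T}.

\section{Polynomial functors}

This section is algebraic. The material is standard (compare \cite{DV}), but we need a precise form of it and include the proof.

Let $\fr_m$ be the free group on $x_1,\dots,x_m$, and let $P$ be a contravariant functor from such groups to abelian groups. The endomorphisms that kill one generator induce commuting idempotents on $P(\fr_m)$. Hence
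$$P(\fr_m)=\bigoplus_{S\subset\{1,\dots,m\}}P_S,$$
where killing $x_a$ acts on $P_S$ by $0$ if $a\in S$, and by $1$ otherwise. The summand for the full set is the \emph{cross effect} $\cre_mP$. It is an $S_m$-module, and $P_S\cong\cre_{|S|}P$. Taking cross effects is exact. The functor has \emph{degree at most $N$} if $\cre_rP=0$ for all $r>N$.

Let $\psi^n$ be the endomorphism of $\fr_m$ raising each generator to the $n$-th power. We use the same letter for the operator it induces. Call a homomorphism \emph{monomial} if it sends each generator to a generator or to $1$. Monomial homomorphisms commute with $\psi^n$.

\begin{lemma}\label{l:poly}
Let $P$ have degree at most $N$, and let $\kk\subset\Q$ be a subring containing $1/N!$.

(a) One has $\prod_{i=0}^N(\psi^n-n^i)=0$ on $P(\fr_m)$.

(b) There are orthogonal idempotents $e_0,\dots,e_N$ on $P(\fr_m)\otimes\kk$ such that $\psi^n=\sum_in^ie_i$ for all $n\in\Z$.

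(c) Put $C_i=e_i(\cre_iP\otimes\kk)$. There is an isomorphism
$$e_i\bigl(P(\fr_m)\otimes\kk\bigr)\cong\Hom_{S_i}\bigl(H_1(\fr_m)^{\otimes i},C_i\bigr),$$
natural for monomial homomorphisms.
\end{lemma}

\begin{proof}
We start with (b). Consider the free product of $N+2$ copies of $\fr_m$, with generators $x_{a,b}$, $0\leq b\leq N+1$. Define
$$\alpha(x_a)=x_{a,0}^n\,x_{a,1}\cdots x_{a,N+1},\qquad\beta(x_{a,b})=x_a .$$
For $T\subset\{1,\dots,N+1\}$ let $\eta_T$ kill the copies indexed by $T$. Then $\beta\eta_T\alpha=\psi^{n+N+1-|T|}$.

The operator $\sum_T(-1)^{|T|}P(\eta_T)$ projects onto the summands $P_S$ for which $S$ meets each of the last $N+1$ copies. These summands vanish. So the $(N+1)$-st finite difference of $n\mapsto\psi^n$ is zero, and over $\kk$ we can write $\psi^n=\sum_{i\leq N}n^ie_i$. The coefficients of a polynomial function of degree at most $N$ are unique over $\kk$. Therefore $\psi^n\psi^{n'}=\psi^{nn'}$ gives $e_ie_j=\delta_{ij}e_i$, and $\psi^1=1$ gives $\sum e_i=1$.

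We prove (a) and (c) by induction on $N$. For $N=0$ the functor is constant and both are clear. For $v\in P(\fr_m)$ and $y_1,\dots,y_N\in\fr_m$, pull $v$ back along $x_a\mapsto y_a$. Let $\theta(v)(y_1,\dots,y_N)$ be the component of the result in $\cre_NP$.

This expression is additive in each $y_a$. For instance, the homomorphism with first argument $y_1y_1'$ factors through $\fr_{N+1}$ by $x_1\mapsto x_1x_1'$. The only summands $P_S\subset P(\fr_{N+1})$ that contribute are those where $S$ contains $x_2,\dots,x_N$ and at least one of $x_1,x_1'$. The summand containing both is $\cre_{N+1}P=0$. The other two give the values at $y_1$ and at $y_1'$.

We obtain a natural transformation
$$\theta\colon P\to R,\qquad R(\fr_m)=\Hom_{S_N}\bigl(H_1(\fr_m)^{\otimes N},\cre_NP\bigr).$$
The functor $R$ has degree at most $N$, and evaluation at $x_1\otimes\dots\otimes x_N$ identifies $\cre_NR$ with $\cre_NP$. Under this identification $\theta$ is the identity on $\cre_N$. Hence the kernel and the cokernel of $\theta$ have degree at most $N-1$.

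Since $\psi^n=n^N$ on $R$, part (a) follows by induction. Over $\kk$, the idempotent $e_N$ is $1$ on $R$ and $0$ on the kernel and the cokernel. So $\theta$ restricts to an isomorphism $e_NP\cong R$, while $e_iP=e_i\ker\theta$ for $i<N$. Part (c) follows by induction.
\end{proof}

\section{Eigenspaces of the cabling maps}

\begin{prop}\label{p:degree}
The functor $P_t$ has degree at most $1+\frac t{d-3}$ in the case of homotopy, and at most $\max(1,\frac{2t}{d-3})$ in the case of homology.
\end{prop}

\begin{proof}
Take an arc body with $r\geq2$ handles and consider the cube obtained by deleting handles. On homotopy and homology groups, the maps of this cube have compatible sections, induced by the homomorphisms that kill generators. Taking fibers one direction at a time, we see that $\cre_rP_t$ is $\pi_t$ of the total fiber of the cube, respectively $H_t$ of the total fiber of the cube of chains. By Corollary~\ref{c:gk} with $l=1$, it vanishes for $t<(r-1)(d-3)$, respectively for $t<r(d-3)/2$.
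\end{proof}

For the rest of the paper we put
\begin{equation}\label{eq:N}
N=N(q,k)=\begin{cases}\bigl\lfloor\frac{q+d-3}{d-k-2}\bigr\rfloor&\text{if }h_q=\pi_q,\\[2pt] 2q+2&\text{if }h_q=H_q,\end{cases}
\qquad\kk=\Z[\tfrac1{N!}].
\end{equation}

\begin{definition}
Whenever $P_t$ has degree at most $N$, let $C_{i,t}=e_i(\cre_iP_t\otimes\kk)$. This is a $\kk[S_i]$-module. It consists of the Brunnian classes of $i$-component string links in $M$ that are multiplied by $n^i$ when every component is cabled $n$ times.
\end{definition}

\begin{thm}\label{t:one}
Let $k=1$. On $h_q\hemb(D^1,M)$ one has
$$\Phi_n\Phi_{n'}=\Phi_{nn'},\qquad\prod_{i=0}^N(\Phi_n-n^i)=0.$$
There is a unique decomposition
$$h_q\hemb(D^1,M)\otimes\kk=\bigoplus_{i=0}^Nh_q^{(i)}$$
such that every $\Phi_n$ acts on $h_q^{(i)}$ as $n^i$. Moreover $h_q^{(i)}\cong(C_{i,q})^{S_i}$.
\end{thm}

\begin{proof}
By Proposition~\ref{p:degree}, $P_q$ has degree at most $N$. Apply Lemma~\ref{l:poly} with $m=1$.
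\end{proof}

\begin{remark}
Since $\Phi_n$ is a map of spaces, Hodge degrees add under Whitehead products and are respected by the coproduct in rational homology. The summand $h_q^{(0)}$ vanishes for $q>0$, because $F$ of a collar is contractible.
\end{remark}

\section{The Euclidean case}

Let $\Gamma$ be the category of finite pointed sets. The homotopy and homology groups of configuration spaces in $\mathbb R^d$ form contravariant functors on $\Gamma$ \cite[Corollary~5.2]{T}. Denote the one in degree $t$ by $L_t$. The Hodge decomposition of \cite{T} is that of the cohomology of the associated cosimplicial groups $L_t^\bullet\otimes\Q$.

\begin{thm}\label{t:eucl}
Let $M=D^d$, $d\geq4$. The rational eigenspace $h_q^{(i)}\otimes\Q$ of Theorem~\ref{t:one} is isomorphic to the $i$-th Hodge summand of \cite{T} in degree $q$. More precisely, the cabling maps act on the spectral sequence of embedding calculus, and $\Phi_n$ acts on the $i$-th Hodge summand of its second page as $n^i$.
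\end{thm}

\begin{proof}
Let $A$ be an arc body with one handle. Let $\mathcal O$ be the poset of subsets $V\subset A$ that are disjoint unions of an open collar and finitely many open balls. For $d\geq4$, embedding calculus converges for $F$ \cite{GW} and for $C_*F$ \cite{We,AT1}. That is, $F(A)\simeq\holim_{V\in\mathcal O}F(V)$, and likewise for chains.

An endomorphism $G$ of $A$ acts on $\mathcal O$. Together with the conjugation maps $F(GV)\to F(V)$ it acts on the Bousfield--Kan spectral sequence, whose second page is
$$E_2^{s,t}={\lim}^s_{V\in\mathcal O}\,h_tF(V).$$
Evaluation at the centers of the balls identifies $F(V)$ with a configuration space, so $h_tF(V)=L_t(\pi_0V)$. Here the collar is the base point of $\pi_0V$. Conjugation by $G$ respects this identification, because $G$ is isotopic to the identity.

We recall the computation of these derived limits from \cite{AT1}, keeping track of naturality. By the Yoneda lemma,
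$$E_2^{s,t}=\Ext^s_\Gamma\Bigl(\hocolim_V\Z\bigl[\mathrm{Map}_*(-,\pi_0V)\bigr],\,L_t\Bigr).$$
The components of $V$ are contractible, so $\Z[\mathrm{Map}_*(S,\pi_0V)]\simeq C_*\mathrm{Map}_*(S,V)$. The sets $V$ containing a given finite subset of the interior of $A$ form a cofiltered poset. Hence $\hocolim_V\mathrm{Map}_*(S,V)\to\mathrm{Map}_*(S,A)$ is a weak equivalence. Thus
$$E_2^{s,t}=\Ext^s_\Gamma\bigl(C_*\mathrm{Map}_*(-,A),L_t\bigr),$$
and $G$ acts through the pointed self-map of $A\simeq S^1$ that it defines.

For the circle, this group is $H^s(L_t^\bullet)$. Pirashvili \cite{Pi} showed that its rational Hodge decomposition is the splitting by the homology functors of $\mathrm{Map}_*(-,S^1)$, the $i$-th summand coming from $H_i$. A self-map of degree $n$ acts on $H_i$ of a torus as $n^i$. So it acts on the $i$-th summand as $n^i$.

The groups $H^s(L_t^\bullet)$ are finitely generated, and only finitely many are nonzero in each total degree. By the collapse theorems of \cite{LTV,ALTV}, the sum of their ranks over $t-s=q$ is the rank of $h_qF(A)$. Hence our spectral sequence degenerates rationally. Comparing eigenspaces of $\Phi_2$ finishes the proof.
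\end{proof}

\part{Knots of higher dimension}

\section{Slicing a knot into string links}\label{s:slice}

Let $2\leq k\leq d-3$. We view a $k$-handle as the product of a $1$-handle and a cube $I^{k-1}$. We cable in the first factor and cut the second factor into pieces.

Write $B=B'\times B''$, where $B'$ contains the vertical direction and has dimension $d-k+1\geq4$. Write $D=D'\times D''$ accordingly, and choose a cube $I^{k-1}$ in the interior of $D''$. In $B'$ choose bodies $K_0\subset U\subset K$ as follows: $K_0$ is a low cylinder over $D'$, $K$ is a tall one, and $U$ is $K_0$ with one unknotted $1$-handle attached inside $K$. For $W\subset I^{k-1}$ put
$$
A(W)=(K_0\times D'')\;\cup\;\bigl(K\times(D''\setminus\operatorname{int}I^{k-1})\bigr)\;\cup\;(U\times W).
$$
The first two pieces are a floor and a surrounding wall, and together they form a collar. The body $A(I^{k-1})$ is this collar with an unknotted $k$-handle. So $F(A(I^{k-1}))\simeq\hemb(D^k,M)$.

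Fix $n\in\Z$. The first part of the proof of Proposition~\ref{p:functor}, applied in dimension $d-k+1$, gives an isotopy $g_t$ supported in the interior of $K$ with
$$g_0=\mathrm{id},\qquad g_1(K_0)\subset K_0,\qquad g_1(U)\subset U,$$
such that $g_1$ induces $x\mapsto x^n$ on $\pi_1U$. Let $\rho\colon B''\to[0,1]$ be smooth, equal to $1$ on $I^{k-1}$, and supported in the interior of $D''$. Then
$$G_n(y,w)=(g_{\rho(w)}(y),w)$$
is an endomorphism of every body $A(W)$. We define the \emph{cabling map} of $\hemb(D^k,M)$ to be $\Phi_n=F(G_n)$.

Let $N$ be as in \eqref{eq:N}. Choose open intervals $J_0,\dots,J_N$ with disjoint closures in the interior of $I$. For $T\subset\{0,\dots,N\}$ put $X_T=I\setminus\bigcup_{a\in T}J_a$. For a tuple $S=(S_1,\dots,S_{k-1})$ of such subsets put
$$W_S=X_{S_1}\times\dots\times X_{S_{k-1}},\qquad\partial W_S=W_S\cap\partial I^{k-1}.$$
Let $\mathcal P$ be the poset of tuples in which every $S_b$ is nonempty.

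\begin{lemma}\label{l:arcs}
For $S\in\mathcal P$, $A(W_S)$ is an arc body with one handle for each component of $W_S$ disjoint from $\partial I^{k-1}$. Thus $H_1A(W_S)=H_0(W_S,\partial W_S)$. Inclusions between these bodies induce monomial homomorphisms, and $G_n$ induces $\psi^n$.
\end{lemma}

\begin{proof}
Each component of $W_S$ is a box. An interior box, multiplied by the handle of $U$, is a $1$-handle. A box that meets $\partial I^{k-1}$ does so in a union of its faces, no two of which are opposite. Its product with the handle of $U$ is then a ball attached to the collar along a disc, which does not change the isotopy type. The other claims follow from this description.
\end{proof}

\begin{lemma}\label{l:model}
In the case of homotopy, the map
$$F(A(I^{k-1}))\to\holim_{S\in\mathcal P}F(A(W_S))$$
is $(q+1)$-connected. In the case of homology, the same holds with $C_*F$ in place of $F$.
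\end{lemma}

\begin{proof}
We factor the map by cutting one coordinate at a time. At step $b$, the sets $S_1,\dots,S_{b-1}$ are nonempty, $S_b$ varies, and the later sets are empty.

For fixed $S_1,\dots,S_{b-1}$ we have an $(N+1)$-cube, obtained by attaching the $N+1$ slabs that lie over the intervals $\overline J_a$. As in Lemma~\ref{l:arcs}, each slab consists of handles of index $l=k-b+1$ and of balls attached along discs. The body to which the slabs are attached has handles of smaller index. So Corollary~\ref{c:gk} applies.

The $b$-th map is the homotopy limit, over $S_1,\dots,S_{b-1}$, of the comparison maps of these cubes. The indexing poset has a nerve of dimension $(b-1)N$, so at most this much connectivity is lost.

In the case of homotopy, put $c=d-k-2$. The $b$-th map has connectivity at least
$$3-d+(N+1)(c+b-1)-(b-1)N\;\geq\;3-d+(N+1)c\;\geq\;q+1 .$$
In the case of homology, $d-2l-1\geq1+2(b-1)$. The connectivity is at least
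$$\tfrac12(N+1)\bigl(1+2(b-1)\bigr)-(b-1)N\;\geq\;\tfrac12(N+1)\;>\;q+1.\qedhere$$
\end{proof}

The next lemma shows that each Hodge degree occupies a single column of the resulting spectral sequence.

\begin{lemma}\label{l:lim}
Let $i\leq N$ and let $C$ be a $\kk[S_i]$-module. Then
$$
{\lim}^s_{S\in\mathcal P}\Hom_{S_i}\bigl(H_0(W_S,\partial W_S)^{\otimes i},C\bigr)=
\begin{cases}(C\otimes\sgn^{k-1})^{S_i}&\text{if }s=i(k-1),\\0&\text{otherwise.}\end{cases}
$$
\end{lemma}

\begin{proof}
Subdivide $I$ at the endpoints of the $J_a$ and use cellular chains. A point of $I^i$ has only $i\leq N$ coordinates, so they all avoid some $J_a$. Thus the subcomplexes $(X_{\{a\}})^i$, $0\leq a\leq N$, cover $I^i$. Their intersections are the $(X_T)^i$. By Mayer--Vietoris there is an $S_i$-equivariant quasi-isomorphism
$$\hocolim_{T\neq\emptyset}C_*(X_T,\partial I)^{\otimes i}\to C_*(I,\partial I)^{\otimes i}.$$
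The homology of the target is $\Z$ in degree $i$, with the sign action. For $T\neq\emptyset$, the homology of $(X_T,\partial I)$ is free and concentrated in degree $0$.

Now take the tensor product over the $k-1$ coordinates and apply $\Hom(-,C)$. Finally take $S_i$-invariants, which is exact over $\kk$.
\end{proof}

\section{Hodge decomposition in every dimension}

\begin{thm}\label{t:main}
Let $M$ be a compact $d$-manifold with nonempty boundary and let $1\leq k\leq d-3$. Let $h_q=\pi_q$ with $q\geq2$, or let $h_q=H_q$ and $d\geq2k+2$. With $N$ and $\kk$ as in \eqref{eq:N},
$$
h_q\hemb(D^k,M)\otimes\kk\;\cong\;\bigoplus_{i=0}^N\bigl(C_{i,\,q+i(k-1)}\otimes\sgn^{k-1}\bigr)^{S_i}.
$$
The summands are the quotients of a filtration preserved by the cabling maps, and $\Phi_n$ acts on the $i$-th quotient as $n^i$.
\end{thm}

\begin{proof}
For $k=1$ this is Theorem~\ref{t:one}, so let $k\geq2$. By Lemmas~\ref{l:arcs} and~\ref{l:model}, the group is computed by the spectral sequence \cite{BK} of a finite homotopy limit,
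\begin{equation}\label{eq:ss}
E_2^{s,t}={\lim}^s_{S\in\mathcal P}\,P_t\bigl(\pi_1A(W_S)\bigr),\qquad0\leq s\leq N(k-1).
\end{equation}
Only the total degrees $t-s=q-1,\,q,\,q+1$ matter. In the case of homotopy we have $q\geq2$, so the terms of total degree $q$, and the sources and targets of their differentials, are abelian groups away from the fringe. We may therefore tensor with $\kk$.

In these total degrees $t\leq q+1+N(k-1)$. We claim that $P_t$ has degree at most $N$. For homotopy, put $c=d-k-2$, so that $c<d-3$ and $q+d-2\leq(N+1)c$. Then
$$t+d-3\leq(N+1)c+N(k-1)=N(d-3)+c<(N+1)(d-3).$$
For homology,
$$2t\leq N+2N(k-1)=N(2k-1)\leq N(d-3).$$
In both cases the claim follows from Proposition~\ref{p:degree}.

All maps in the diagram are monomial. By Lemma~\ref{l:poly}(c) and Lemma~\ref{l:arcs}, the coefficient system of \eqref{eq:ss} therefore splits over $\kk$ as
$$\bigoplus_{i=0}^N\Hom_{S_i}\bigl(H_0(W_S,\partial W_S)^{\otimes i},C_{i,t}\bigr),$$
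and $G_n$ acts on the $i$-th summand as $n^i$. By Lemma~\ref{l:lim},
$$E_2^{i(k-1),\,t}\otimes\kk=(C_{i,t}\otimes\sgn^{k-1})^{S_i},$$
and the remaining columns vanish. The operator $\Phi_n$ acts on the column $s=i(k-1)$ as $n^i$.

The Vandermonde matrix $(n^i)_{0\leq n,i\leq N}$ is invertible over $\kk$. So there are $a_n\in\kk$ with $\sum_na_nn^i=i$ for $0\leq i\leq N$. The operator $\Theta=\sum_na_n\Phi_n$ commutes with the differentials and acts on the column $s=i(k-1)$ as multiplication by $i$. Differences of distinct numbers among $0,\dots,N$ are units in $\kk$. Hence all differentials entering or leaving total degree $q$ vanish, and the eigenspaces of $\Theta$ split the filtration of $h_q\otimes\kk$.
\end{proof}

We call the $i$-th summand the part of \emph{Hodge degree} $i$.

\begin{cor}\label{c:period}
(a) For odd $k$, the groups in Theorem~\ref{t:main} are determined by the Hodge decomposition of ordinary long knots in $M$:
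$$h_q\hemb(D^k,M)\otimes\kk\cong\bigoplus_ih^{(i)}_{q+i(k-1)}\hemb(D^1,M).$$

(b) For $k\geq3$, the Hodge degree $i$ parts of $h_q\hemb(D^k,M)$ and of $h_{q+2i}\hemb(D^{k-2},M)$ are isomorphic, once enough primes are inverted for Theorem~\ref{t:main} to apply to both.
\end{cor}

\begin{proof}
For (a), compare Theorem~\ref{t:main} with Lemma~\ref{l:poly}(c) for $m=1$. In (b), both groups are $(C_{i,q+i(k-1)}\otimes\sgn^{k-1})^{S_i}$.
\end{proof}

\begin{remark}
Let $M=D^d$. The linking class of two-component string links lies in $C_{2,d-3}$, and exchanging the components multiplies it by $(-1)^{d-1}$. By the formula, it gives a class of $k$-dimensional knots in degree $d-2k-1$ exactly when $d-k$ is even. This is the class of the one-edge graph in \cite{AT2,FTW}.
\end{remark}

\section{Small primes}

Some primes have to be inverted in Theorem~\ref{t:main}. For fixed $k\geq3$ and large $d$, the connectivity of the space of long knots \cite{Bu} gives
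$$\pi_{d-2k}\hemb(D^k,D^d)\cong\pi_{d-k+1}V_{d,k},$$
where $V_{d,k}$ is the Stiefel manifold. This group depends on $d-k$ modulo $4$, and not only modulo $2$ \cite{Pa}. Still, part of the decomposition survives at every prime, and it survives at the level of spaces. The argument is the telescope method familiar from Lie groups \cite{MNT}.

\begin{thm}\label{t:split}
Let $1\leq k\leq d-3$, let $X$ be the component of the unknot in $\hemb(D^k,D^d)$, and let $p$ be a prime. There is a weak equivalence
$$X_{(p)}\simeq\prod_{a\in\Z/(p-1)}X_a,$$
such that $\pi_q(X_a)\otimes\Q$, $q\geq2$, is the sum of the parts of Hodge degree $i\equiv a\pmod{p-1}$.
\end{thm}

\begin{proof}
Let $g\geq2$ be a primitive root modulo $p$ and put $\Phi=\Phi_g$. Each $\pi_qX$, $q\geq1$, is annihilated by a product of factors $\Phi-g^i$. For $k=1$ this is Lemma~\ref{l:poly}(a). For $k\geq2$, the group $\pi_qX$ has a finite filtration whose quotients are subquotients of terms of \eqref{eq:ss}, and Lemma~\ref{l:poly}(a) applies to each term without inverting any prime.

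For $r\geq1$, choose a product $f_r(z)$ of factors $z-g^i$ such that $f_r(\Phi)$ annihilates $\pi_1X,\dots,\pi_rX$ and every residue of $i$ modulo $p-1$ occurs. The ring $\Z_{(p)}[z]/(f_r)$ is a product of $p-1$ local rings, one for each residue $a$, with maximal ideals $(p,z-g^a)$. This splits each $\pi_qX_{(p)}$ into $p-1$ summands, independently of $r\geq q$. Let $\varepsilon_{a,r}\in\Z_{(p)}[z]$ represent the idempotent of the $a$-th factor.

Connected sum makes $X_{(p)}$ a connected H-space. So there is a self-map of $X_{(p)}$ inducing $\varepsilon_{a,r}(\Phi)$ on homotopy groups. Let $X_a$ be the mapping telescope of these self-maps for $r=1,2,\dots$.

For $r\geq q$, the $r$-th map acts on $\pi_q$ as the projection onto the $a$-th summand. For every $r$ it is invertible on that summand, since $\varepsilon_{a,r}\equiv1$ modulo $(p,z-g^a)$. Hence $X_{(p)}\to X_a$ is an isomorphism on the $a$-th summand of $\pi_q$ and is zero on the others. The product of these maps is a weak equivalence. The last claim follows from Theorem~\ref{t:main}, because $g^i\equiv g^a\pmod p$ exactly when $i\equiv a\pmod{p-1}$.
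\end{proof}

\begin{thebibliography}{ALTV}
\bibitem[ALTV]{ALTV} G. Arone, P. Lambrechts, V. Turchin, I. Voli\'c, Coformality and rational homotopy groups of spaces of long knots, Math. Res. Lett. 15 (2008).
\bibitem[AT1]{AT1} G. Arone, V. Turchin, On the rational homology of high-dimensional analogues of spaces of long knots, Geom. Topol. 18 (2014).
\bibitem[AT2]{AT2} G. Arone, V. Turchin, Graph-complexes computing the rational homotopy of high dimensional analogues of spaces of long knots, Ann. Inst. Fourier 65 (2015).
\bibitem[BH]{BH} P. Boavida de Brito, G. Horel, Galois symmetries of knot spaces, Compos. Math. 157 (2021).
\bibitem[BK]{BK} A. K. Bousfield, D. M. Kan, Homotopy limits, completions and localizations, Lecture Notes in Math. 304, Springer, 1972.
\bibitem[Bu]{Bu} R. Budney, A family of embedding spaces, Geom. Topol. Monogr. 13 (2008).
\bibitem[BFG]{BFG} D. Burghelea, Z. Fiedorowicz, W. Gajda, Adams operations in Hochschild and cyclic homology of de Rham algebra and free loop spaces, K-Theory 4 (1991).
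\bibitem[DV]{DV} A. Djament, C. Vespa, Sur l'homologie des groupes d'automorphismes des groupes libres \`a coefficients polynomiaux, Comment. Math. Helv. 90 (2015).
\bibitem[FTW]{FTW} B. Fresse, V. Turchin, T. Willwacher, The rational homotopy of mapping spaces of $E_n$ operads, arXiv:1703.06123.
\bibitem[G]{G} T. Goodwillie, Calculus II: Analytic functors, K-Theory 5 (1992).
\bibitem[GK]{GK} T. Goodwillie, J. Klein, Multiple disjunction for spaces of smooth embeddings, J. Topol. 8 (2015).
\bibitem[GW]{GW} T. Goodwillie, M. Weiss, Embeddings from the point of view of immersion theory II, Geom. Topol. 3 (1999).
\bibitem[HM]{HM} K. Habiro, G. Massuyeau, The Kontsevich integral for bottom tangles in handlebodies, Quantum Topol. 12 (2021).
\bibitem[Ka]{Ka} M. Katada, Actions of automorphism groups of free groups on spaces of Jacobi diagrams I, Ann. Inst. Fourier 73 (2023).
\bibitem[KSA]{KSA} A. Kricker, B. Spence, I. Aitchison, Cabling the Vassiliev invariants, J. Knot Theory Ramifications 6 (1997).
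\bibitem[Ku]{Ku} G. Kuperberg, Odd Vassiliev invariants vanish at four loops, arXiv:2608.11334.
\bibitem[LTV]{LTV} P. Lambrechts, V. Turchin, I. Voli\'c, The rational homology of spaces of long knots in codimension $>2$, Geom. Topol. 14 (2010).
\bibitem[MNT]{MNT} M. Mimura, G. Nishida, H. Toda, Mod $p$ decomposition of compact Lie groups, Publ. RIMS 13 (1977).
\bibitem[Pa]{Pa} G. F. Paechter, The groups $\pi_r(V_{n,m})$ I, Quart. J. Math. 7 (1956).
\bibitem[Pi]{Pi} T. Pirashvili, Hodge decomposition for higher order Hochschild homology, Ann. Sci. \'Ec. Norm. Sup\'er. 33 (2000).
\bibitem[T]{T} V. Turchin, Hodge decomposition in the homology of long knots, arXiv:0812.0204; published as Hodge-type decomposition in the homology of long knots, J. Topol. 3 (2010).
\bibitem[TW]{TW} V. Turchin, T. Willwacher, Hochschild--Pirashvili homology on suspensions and representations of $Out(F_n)$, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
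\bibitem[We]{We} M. Weiss, Homology of spaces of smooth embeddings, Q. J. Math. 55 (2004).
\bibitem[Wi]{Wi} T. Willwacher, Configuration spaces of points and real Goodwillie--Weiss calculus, preprint, 2023.
\end{thebibliography}

\end{document}
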